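# Einstein–Finsler metrics on every open manifold, and the failure of Schur's lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$, an arbitrarily $C^0$-small anisotropic conformal change of a Riemannian metric of bounded geometry solves $\mathrm{Ric}=K(x)F^2$ outside a family of small disjoint balls. Here $K$ is any function with bounded derivatives of all orders. Hence Schur's lemma for the Ricci curvature is false in Finsler geometry, and every open manifold of dimension at least three carries Finsler metrics of every constant Ricci curvature.

## 1. Introduction

A Finsler metric $F$ is always smooth and strongly convex on all of $TM\setminus0$. It is *reversible* if $F(-y)=F(y)$, and *Einstein* if $\mathrm{Ric}=K(x)F^2$ for a function $K$ on $M$.

Javaloyes and Soares [JS] studied anisotropic conformal changes $L\mapsto\lambda(x,y)L$, and proved that they preserve lightlike geodesics and their focal points. The effect on null flag curvature is computed in [IJM]. In the positive definite case any two metrics are anisotropically conformal, and the question becomes how much curvature such a change can prescribe. This leads to two well-known problems [BR, §5].

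**The Schur problem.** *Must $K$ be constant on a connected Einstein–Finsler manifold of dimension $n\ge3$?* The answer is yes for Randers metrics (Robles; see [BR]), for Berwald metrics [DKY], and more generally for weakly Landsberg metrics (Villaseñor [V]). The general problem was still listed as open in 2026 [ASKS, HVF].

**Chern's question.** *Does every manifold carry a Finsler metric of constant Ricci curvature?* This is classical for surfaces. In higher dimensions there are examples from special constructions, such as Zermelo navigation [BR]. On arbitrary open manifolds Gromov's h-principle gives arbitrarily pinched incomplete metrics [St], but it applies to inequalities and does not solve the equation.

We settle the first problem, and the second for open manifolds. A metric has *bounded geometry* if it has positive injectivity radius and its curvature is bounded together with all covariant derivatives.

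**Theorem A.** Let $(M,g)$ be a connected Riemannian manifold of bounded geometry and dimension $n\ge3$. Let $K\in C^\infty(M)$ be bounded together with all its derivatives. Let $x_0\in M$ and $\delta>0$. Then there are a reversible Finsler metric $F$ on $M$ and a locally finite union $Z\not\ni x_0$ of disjoint smoothly embedded closed balls such that
$$e^{-\delta}|y|_g\le F(y)\le e^{\delta}|y|_g,\qquad \mathrm{Ric}_F=KF^2\quad\text{over }M\setminus Z.$$
If $M$ is closed, one can also arrange $\mathrm{vol}_g Z<\delta$.

**Corollary B (Schur's lemma fails).** For $n\ge3$, every smooth function germ $K$ on $\mathbb R^n$ satisfies $\mathrm{Ric}_F=KF^2$ for some germ of reversible Finsler metric. Every connected noncompact $n$-manifold carries a reversible Einstein–Finsler metric with nonconstant $K$.

**Corollary C (Chern's question for open manifolds).** Let $M$ be connected, $n\ge3$ and $c\in\mathbb R$. If $M$ is noncompact, it carries a reversible Finsler metric with $\mathrm{Ric}=cF^2$. If $M$ is closed, it carries one satisfying this equation outside any prescribed nonempty open set.

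The Einstein metrics in the corollaries are not claimed to be complete. By Bonnet–Myers, completeness is impossible on an open manifold when $c>0$, and $Z$ cannot in general be empty in Theorem A. Chern's question for closed manifolds is not settled here.

**Method.** We vary the metric by contact transformations, viewing curvature as an invariant of Jacobi curves [AZ, AD]. The linearized equation then has leading part $X^3\Delta$, where $X$ is the geodesic vector field and $\Delta$ is elliptic on each fibre. Allowing errors over $Z$ lets us invert $X$, as in geometric control theory [BLR].

The main difficulty is the $n$-dimensional cokernel of $\Delta$ over each point. We overcome it by starting from norms whose unit spheres have no planar shadow boundary. For these norms the velocity averaging estimate of [GLPS] has a converse. A Nash–Moser iteration with an approximate inverse, as in [Ze], finishes the proof.

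## 2. Set-up

Let $\pi:S\to M$ be the unit cosphere bundle, with its Sasaki metric and points $(x,\theta)$. We describe a Finsler metric by its dual norm $H$, a function on $S$ extended 1-homogeneously. Every $H$ that is $C^2$-close to $1$ on the fibres defines a Finsler metric.

### The background metric

**Lemma 1.** There is an even function $H_0$ on $S$, with bounded derivatives of all orders and arbitrarily close to $1$ in any given $C^m$, with the following property. In orthonormal frames, its restrictions to the fibres lie in a compact family $\mathcal N\subset C^\infty(S^{n-1})$. There are $c,C>0$ such that for $H_*\in\mathcal N$, $y=\nabla H_*$, unit $\xi\in\mathbb R^n$, $v\in\mathbb C^n$ and $0<s\le1$,
$$\int_{|\xi\cdot y(\theta)|\le s}d\theta\le Cs,\qquad \int_{|\xi\cdot y(\theta)|\le s}|\theta\cdot v|^2d\theta\ge cs|v|^2.\tag{1}$$

*Proof.* Cover $M$ by balls that fall into $J$ classes, each consisting of disjoint balls. Choose orthonormal frames on the balls and a subordinate partition of unity $\chi_\alpha$, all with uniformly bounded derivatives.

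Put $d_0=2$. We choose homogeneous polynomials $Q_1,\dots,Q_J$ of increasing even degrees $d_j$ such that, for every unit $\xi$, the restriction of $\partial_\xi Q_j$ to $S^{n-1}\cap\xi^\perp$ is not a polynomial of degree $<d_{j-1}$. This is possible for the following reason. The map $Q\mapsto\partial_\xi Q|_{\xi^\perp}$ is onto the homogeneous polynomials of degree $d_j-1$. Since $n-1\ge2$, for large $d_j$ the bad $Q$ form a subspace of codimension at least $n$. The union of these subspaces over $\xi\in S^{n-1}$ has measure zero.

Consider the compact family of all $Q=\sum c_jQ_j\circ O_j$ with $c_j\ge0$, $\sum c_j=1$ and $O_j\in O(n)$. Looking at the largest $j$ with $c_j\neq0$ shows that $\partial_\xi Q$ is not linear on $S^{n-1}\cap\xi^\perp$. By compactness, its distance from the linear functions is bounded below.

Let $\mathcal N=\{1+tQ\}$, with $t>0$ small and fixed. The set $\{\xi\cdot y=0\}$ is a regular level set. It is a graph over the equator $\theta'\in S^{n-1}\cap\xi^\perp$ of the form
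$$\xi\cdot\theta=-t\,\partial_\xi Q(\theta')+O(t^2).$$
For small $t$ it therefore lies in no hyperplane through the origin. Compactness now gives (1). Take $H_0=1+t\sum_\alpha\chi_\alpha Q_{j(\alpha)}$, where $j(\alpha)$ is the class of the ball $\alpha$ and $Q_{j(\alpha)}$ is evaluated in its frame. ∎

### Rescaling and conventions

Replace $g$ by $\tau^2g$ and $K$ by $\tau^{-2}K$, with $\tau$ large, keeping $H_0$ as a function of directions. **From now on all lengths and norms refer to the rescaled metric, and all constants are independent of large $\tau$.**

Write $|\cdot|_m$ for the uniform $C^m$ norm and $\|\cdot\|$ for the $L^2$ norm. Put $r=n+10$. We consider
$$H=e^uH_0,\qquad u\text{ even},\qquad |u|_r\le\varepsilon.$$
Let $X$ be the geodesic vector field of $H$ on $S$, and $\phi_t$ its flow. Let $\mathrm{Ric}(u)$ be $\mathrm{Ric}_F/F^2$, regarded as a function on $S$ through the Legendre map. It is a smooth function of the 4-jet of $u$.

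The symbol $o(1)$ denotes a quantity tending uniformly to $0$ as $\varepsilon\to0$ and $\tau\to\infty$. In normal coordinates on a ball of any fixed radius, $H$ is $o(1)$-close in $C^r$ to an $x$-independent norm $H_*\in\mathcal N$. We call this the *flat model*. In it, $X=y(\theta)\cdot\partial_x$. All statements below assume that $\varepsilon$ and $1/\tau$ are small enough.

Convolution in charts gives smoothing operators $S_\mu$, $\mu\ge1$, that preserve even functions and satisfy
$$|S_\mu v|_{m+j}\le C_{m,j}\mu^j|v|_m,\qquad |v-S_\mu v|_m\le C_{m,j}\mu^{-j}|v|_{m+j}.$$
Put $D_j=C_{r,j}$. For $0<h\le 1$, call $u$ *$h$-admissible* if it is even, $|u|_r\le\varepsilon$, and $|u|_{r+j}\le D_jh^{-j}$ for all $j\ge0$.

### The set $Z$

**Lemma 2.** There is a union $Z\not\ni x_0$ of uniformly separated closed balls, each of which is, in a normal chart, a translate of one of finitely many fixed smooth balls. There is also a function $b\ge0$ on $M$, with bounded derivatives and with support at a uniformly positive distance from $\Omega:=M\setminus Z$. Both are independent of $u$, and
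$$\int_0^2b(\pi\phi_tz)\,dt\ge1\qquad(z\in S).\tag{2}$$
If $M$ is closed, $\mathrm{vol}\,Z/\mathrm{vol}\,M$ can be made smaller than any given number.

*Proof.* We first build a periodic model in $\mathbb R^n$. Let $f(x)=\sum_j3^{-j}\sin2\pi x_j$ and $\Theta(x)=x+cf(x)(1,\dots,1)$, with $c>0$ so small that $\Theta$ is a diffeomorphism.

No segment lies in a level set of a component $\Theta_i$. Otherwise the whole line would, by analyticity, and then $x_i$ and $f$ would be constant on it. This is impossible, because the first nonconstant term of $f$ has greater amplitude than all later terms together.

So every unit segment meets an integer translate of the cell $\mathcal C=\Theta^{-1}((0,1)^n)$. By compactness it meets a translate of a fixed compact set $\mathcal C'\subset\mathcal C$. Choose a smooth closed ball $B\subset\mathcal C$ containing $\mathcal C'$ in its interior. Every segment of length $L_0=1+2\operatorname{diam}\mathcal C$ meets a translate of $\partial B$ in two points a definite distance apart. Hence it meets a translate of the closed disc $D$ obtained by removing a small open disc from $\partial B$. Thicken $D$ to a smooth ball $B'\subset\mathcal C$ of arbitrarily small volume. The model consists of the integer translates of $B'$, each carrying a bump function equal to $1$ near $D$ and supported in the interior of $B'$.

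Now take a maximal 1-separated set $\{x_\alpha\}$ in $M$. Split it into a bounded number of 20-separated classes. We treat the classes in turn, starting with $\{x_0\}$ as a dummy ball.

Suppose the existing balls have diameter at most $1/10$ and mutual distances at least $d$, where $d\le1/10$. For each $x_\alpha$ in the next class, place the model, scaled by a factor $s\ll d/L_0$, in the normal chart at $x_\alpha$. Keep the balls that lie in $B(x_\alpha,5)$ and have distance at least $d/10$ from the existing ones. The enlarged family is again uniformly separated.

A geodesic of duration $2$ starting in $B(x_\alpha,1)$ is $o(1)$-close to a straight segment. By connectedness it contains a point at distance at least $d/2$ from all the old balls. So it has a subarc of duration $d/10$ that stays at distance at least $d/3$ from them. This subarc spends a definite time in the set where a new bump function equals $1$.

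After the last class, let $b$ be a large multiple of the sum of the bump functions. The volume fraction is at most $C\,\mathrm{vol}\,B'$. ∎

## 3. The linearized equation

An operator on $S$ is *vertical* if it differentiates only along the fibres.

Along a geodesic, use a parallel orthonormal frame of the normal bundle, so that the Jacobi equation is $J''+RJ=0$ and $\mathrm{Ric}(u)=\operatorname{tr}R$. Given a function $w$ on $S$, regard $wH$ as a 1-homogeneous function on $T^*M\setminus0$. Let $Y_w$ be its Hamiltonian vector field, which descends to $S$. Let $W$ be the matrix of its fibre Hessian in the dual frame. Define
$$\Delta w=\operatorname{tr}W,\qquad Aw=4\operatorname{tr}(RW),\qquad Bw=-2\operatorname{tr}(R'W)-2Y_wK,$$
$$P=X^3\Delta+XA+B.$$
Because $K$ depends only on $x$, the operators $\Delta,A,B$ are vertical, of order at most two. Their coefficients depend on at most five derivatives of $u$. The coefficients of $A$ and $B$ are $o(1)$, since $R=0$ in the flat model.

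**Lemma 3.** $\;D\mathrm{Ric}(u)[Xw]=\tfrac12Pw-Y_w(\mathrm{Ric}(u)-K)$.

*Proof.* Along an orbit, $(q,p)=(J,J')$ are symplectic coordinates on the contact planes of $\{H=1\}$. In them the vertical Lagrangian is $\{q=0\}$, and the linearized flow is $q'=p$, $p'=-Rq$.

These properties determine $\operatorname{tr}R$. Indeed, another such coordinate system has the form $\hat q=Oq$, $\hat p=O^{-T}(p+Tq)$ with $T$ symmetric. The equation $\hat q'=\hat p$ forces $O$ to be orthogonal and $T=O^{-1}O'$. So $T$ is also skew, and $O$ is constant.

Let $\Psi_s$ be the local flow of $Y_w$, and put $H_s=H\circ\Psi_s$. Then $\partial_s\log H_s|_{s=0}=-Xw$. The map $\Psi_s$ conjugates the flow of $H_s$ to that of $H$. It carries the vertical Lagrangian to $\{J=(sW+O(s^2))J'\}$. So the Ricci curvature of $H_s$, composed with $\Psi_s^{-1}$, is the invariant above for this new Lagrangian. We compute it modulo $s^2$.

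The symplectic coordinates
$$q=(1+\tfrac s2W')(J-sWJ'),\qquad p=(1-\tfrac s2W')J'$$
satisfy
$$q'=p+sEq,\qquad p'=-\big(R-\tfrac s2(W'R+RW')\big)q-sE^Tp,\qquad E=WR+\tfrac12W''.$$
Replace $p$ by $p+\frac s2(E+E^T)q$, and remove the skew part of $E$ by rotating the frame. This gives the normal form, with trace
$$\operatorname{tr}R-s\big(\operatorname{tr}(RW')+\operatorname{tr}E'\big).$$
Therefore
$$-D\mathrm{Ric}(u)[Xw]=Y_w\mathrm{Ric}(u)-\big(\tfrac12X^3\operatorname{tr}W+2X\operatorname{tr}(RW)-\operatorname{tr}(R'W)\big),$$
which is the assertion. ∎

## 4. The basic estimate

Adjoints are taken in $L^2(S)$. Let $\|\cdot\|_*$ be the norm that is $L^2$ in $x$ and $H^{-2}$ along the fibres. Write $\nabla$ for the round connection on the fibres. Then
$$\Delta w=\operatorname{tr}\big((\nabla^2H+HI)^{-1}(\nabla^2(wH)+wHI)\big).$$
For a vector field $v$ on $M$, put
$$\ell_v=\det(\nabla^2H+HI)\,\theta(v).$$
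The cofactor matrix of $\nabla^2H+HI$ is divergence free, and $\nabla^2+I$ annihilates linear functions. Hence $\Delta^*\ell_v=0$.

Let $\Pi$ be the fibrewise orthogonal projection onto the functions $\ell_v$. Then
$$\|(1-\Pi)\chi\|\le C\|\Delta^*\chi\|_*.\tag{3}$$
For $H=1$ this follows from spherical harmonics, since $\Delta=\Delta_{S^{n-1}}+n-1$. It persists for $H$ near $1$, because $\Pi$ and $\Delta^*:L^2\to H^{-2}$ change little in norm and $\Delta^*\Pi=0$.

**Proposition 4.** If $\psi\in C_c^\infty(S)$ and $b\psi=0$, then
$$\|\psi\|\le C\|X\psi\|,\qquad \|\psi\|+\|X\psi\|_{H^{-1/2}}\le C\|\Delta^*X\psi\|_*.$$

*Proof.* In Steps 1–3 we use the flow-invariant Liouville measure, which gives an equivalent $L^2$ norm. We may assume that all functions are real.

*Step 1: control.* Multiply $\chi=\chi\circ\phi_t-\int_0^t(X\chi)\circ\phi_s\,ds$ by $b\circ\phi_t$, integrate over $[0,2]$, and use (2). This gives
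$$\|\chi\|\le C(\|X\chi\|+\|b\chi\|),\tag{4}$$
and in particular the first assertion.

*Step 2: averages of $\ell_v$.* For $f\in C_c^\infty([0,\infty))$ put $M_f\chi=\int_0^\infty f(t)\,\chi\circ\phi_t\,dt$. Then
$$XM_f=M_fX=-f(0)-M_{f'}.\tag{5}$$
Fix $f\ge0$ with $f(0)=1$, and let $f_T(t)=f(t/T)$. For $v$ supported in a ball of radius $L$, let $[v]$ be its $H^{-1/2}(\mathbb R^n)$ norm in the normal chart. We claim that
$$\|M_f\ell_v\|+\|M_{f'}\ell_v\|\le C[v],\qquad \|M_{f_T}\ell_v\|\ge c\sqrt T\,[v].\tag{6}$$
Here $c,C$ are independent of $L,T\ge1$, provided $\varepsilon$ and $1/\tau$ are small depending on $L,T$.

In the flat model, Plancherel's theorem gives
$$\|M_f\ell_v\|^2\asymp\iint|\hat f(\xi\cdot y(\theta))|^2\,|\theta\cdot\hat v(\xi)|^2\,d\theta\,d\xi.$$
The Fourier transforms of $f$ and $f'$, extended by zero, are $O(\langle s\rangle^{-1})$. So the first part of (1) gives the upper bound. Also $|\hat f_T(s)|\ge cT$ for $|s|\le c/T$. By the second part of (1), the $\theta$-integral for $f_T$ is at least
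$$cT^2\min\{1,(T|\xi|)^{-1}\}|\hat v|^2\ge cT\langle\xi\rangle^{-1}|\hat v|^2.$$
This proves (6) in the model.

It remains to show that, for fixed $f$ and $L$, the quantity $\|M_f\ell_v\|^2$ differs from its model value by $o(1)[v]^2$. We have
$$\|M_f\ell_v\|^2=2\int_0^\infty f^\sharp(t)\langle\ell_v\circ\phi_t,\ell_v\rangle\,dt,\qquad f^\sharp(t)=\int_0^\infty f(s)f(s+t)\,ds,$$
and $f^\sharp\in C_c^\infty([0,\infty))$. Write $\pi\phi_t(x,\theta)=x+t\,\bar y(x,t,\theta)$. The function $\bar y$ is $o(1)$-close to $y(\theta)$ in $C^{r-3}$. So we may change variables from $(t,\theta)$ to $(s,\omega)=(t|\bar y|,\bar y/|\bar y|)$, smoothly up to $t=0$. The difference between the true and model quadratic forms becomes
$$\int\!\!\int_0^\infty\!\!\int_{S^{n-1}}\big\langle a(x,s,\omega)v(x+s\omega),v(x)\big\rangle\,d\omega\,ds\,dx.\tag{7}$$
After inserting a cutoff in $x$, the matrix $a$ has fixed compact support and $|a|_{n+3}=o(1)$.

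Suppose first that $a$ is independent of $x$. Then (7) is given by convolution with the kernel $|z|^{1-n}a(|z|,z/|z|)$. Its dyadic piece at $|z|\sim2^{-j}$ has Fourier transform at most $C|a|_2\,2^{-j}\langle2^{-j}\xi\rangle^{-2}$. The sum over $j$ is at most $C|a|_2\langle\xi\rangle^{-1}$.

In general, expand $a$ in a Fourier series in $x$ on a large cube. The $m$-th coefficient has $C^2$ norm at most $C|a|_{n+3}\langle m\rangle^{-n-1}$. The $m$-th exponential acts on $H^{1/2}$ with norm $O(\langle m\rangle^{1/2})$. Summing, (7) is at most $C|a|_{n+3}[v]^2$ in absolute value. This proves (6).

*Step 3: local estimate.* Suppose $b\psi=0$ and $X\psi=\ell_v+e$, with $\psi$ and $v$ supported over a ball of radius $L$. By (5),
$$X(\psi+M_f\ell_v)=e-M_{f'}\ell_v.$$
So (4) and (6) give $\|\psi\|\le C(\|e\|+[v])$. Applying $M_{f_T}$ to the equation gives
$$c\sqrt T\,[v]\le C\|\psi\|+CT\|e\|.$$
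Fix $T$ large. Then $\|\psi\|+[v]\le C\|e\|$, with $C$ independent of $L$.

*Step 4: patching.* For general $\psi$, write $X\psi=\ell_v+e$ with $\ell_v=\Pi X\psi$. Choose functions $\chi_\alpha$ on $M$, supported in balls of radius $L$ with bounded overlap, such that $\sum\chi_\alpha^2=1$ and $|d\chi_\alpha|\le C/L$. Apply Step 3 to
$$X(\chi_\alpha\psi)=\ell_{\chi_\alpha v}+\chi_\alpha e+(X\chi_\alpha)\psi.$$
Summing the squares gives
$$\|\psi\|^2+\sum[\chi_\alpha v]^2\le C\|e\|^2+CL^{-2}\|\psi\|^2.$$
Fix $L$ large and absorb the last term. Fibre integration is bounded on $H^{1/2}$, so by duality $\|\ell_v\|_{H^{-1/2}}^2\le C\sum[\chi_\alpha v]^2$. Now apply (3). ∎

## 5. An almost commuting weight

To obtain a $C^\infty$ solution we need estimates in every Sobolev space, with $\varepsilon$ independent of the order. We get them from a weight that almost commutes both with $X$ and with vertical operators.

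For $\zeta\in T^*S$, let $\xi$ and $\eta$ be its horizontal and vertical parts. Put
$$N_0=(|\xi|^2+|\eta|^2)^{1/2},\qquad\sigma=\zeta(X),\qquad\Sigma=\{\sigma=0\}\setminus0.$$
Let $\mathbf X$ be the cotangent lift of $X$. Its flow $\Phi_t$ preserves $\Sigma$.

**Lemma 5.** There is a smooth positive 1-homogeneous function $N$ on $T^*S\setminus0$ such that
$$N=N_0\ \text{ on }\{\eta=0\},\qquad \mathbf XN=0\ \text{ on $\Sigma$ over }M\setminus\operatorname{supp}b.$$
On $\{N_0=1\}$, the function $\log N$ is uniformly bounded in $C^2$, and is bounded in $C^m$ in terms of $|u|_{r+m}$.

*Proof.* Fix $\beta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Put
$$c(\zeta,t)=\beta\Big(\int_0^tb(\Phi_s\zeta)\,ds\Big),$$
where $b$ is evaluated at the base point. By (2), $c$ vanishes for $|t|\ge2$. On $\Sigma$ define
$$\gamma_0(\zeta)=\int_0^\infty c(\zeta,t)\,(\mathbf X\log N_0)(\Phi_t\zeta)\,dt.$$
Then $\mathbf X\gamma_0=-\mathbf X\log N_0$ wherever $b=0$. We correct $\gamma_0$ so that it vanishes on $\{\eta=0\}$.

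In the flat model, $\xi$ is constant along orbits and $\eta(t)=\eta(0)-t\,\xi\circ dy$. On $\Sigma$ we have $\xi\cdot y=0$, so $|\xi\circ dy|$ is comparable to $|\xi|$. Hence, also for the true flow, $t\mapsto|\eta(\Phi_t\zeta)|^2$ is uniformly strictly convex on $[-10,10]$ whenever $\zeta\in\Sigma$ and $|\eta|\le|\xi|=1$.

It follows that
$$\mathcal T=\{\zeta\in\Sigma:\ \mathbf X|\eta|^2=0,\ |\eta|<|\xi|\}$$
is a hypersurface of $\Sigma$, uniformly transverse to $\mathbf X$, that contains $\Sigma\cap\{\eta=0\}$. It also follows that $(t,\zeta)\mapsto\Phi_t\zeta$ is an open embedding of $(-3,3)\times\mathcal T$ into $\Sigma$. On its image put
$$\gamma_1(\Phi_t\zeta)=c(\zeta,t)\,\beta\big(2|\eta(\zeta)|^2/|\xi(\zeta)|^2\big)\,\gamma_0(\zeta).$$
This extends smoothly by zero to $\Sigma$. It equals $\gamma_0$ on $\{\eta=0\}$, and $\mathbf X\gamma_1=0$ wherever $b=0$.

Finally we extend off $\Sigma$. Let $\alpha$ be the Hilbert form on $S$. It vanishes on vertical vectors and $\alpha(X)=1$. So $\zeta\mapsto\zeta-\sigma\alpha$ projects onto $\{\sigma=0\}$ and preserves $\eta$. Set
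$$N=N_0\exp\big(\beta(4\sigma^2/N_0^2)\,(\gamma_0-\gamma_1)(\zeta-\sigma\alpha)\big).$$
The cutoff vanishes near the kernel $\mathbb R\alpha$ of the projection. The bounds follow from these formulas and the uniform transversality. ∎

We now use the standard semiclassical calculus ([Zw], [DZ, Appendix E]) in a uniformly bounded atlas of $S$. Let $\|\cdot\|_s$ be the norm of $H^s_h$, in which derivatives are measured by $h\partial$. Let $\Psi^m$ be the class of semiclassical operators with uniformly bounded symbols in $S^m=S^m_{1,0}$. Besides the composition formula and elliptic parametrices, we use the following bound. An operator in $\Psi^m$ with principal symbol $p$ has norm $H_h^{s+m}\to H_h^s$ at most
$$C_{s,m}\sup\langle\zeta\rangle^{-m}|p|+O(h^{1/2}).\tag{8}$$

Call a function $a$ *tame* if $|a|_{2+j}\le C_jh^{-j}$ for all $j\ge0$, with fixed constants $C_j$. If $u$ is $h$-admissible, the coefficients of $X,\Delta,A,B$ and the function $\operatorname{div}X$ are tame. For tame $a$, and $\Lambda\in\Psi^{-k}$ with principal symbol $\lambda$, we have in charts
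$$\|a\varphi\|_s\le(C_s|a|_0+O(h))\|\varphi\|_s,\qquad[\Lambda,a]=\frac hi\sum_l(\partial_la)\mathrm{Op}_h(\partial_{\zeta_l}\lambda)+O(h^2)_{H_h^{-k-2}\to L^2}.\tag{9}$$
To see this, dilate the coordinates by $1/h$. The first derivatives of $a$ become $O(h)$ and all higher derivatives become $O(h^2)$. So (9) follows from the Leibniz rule and the ordinary composition formula.

**Lemma 6.** Fix $\vartheta>0$ and an integer $k\ge1$. For all sufficiently small $h$ and every $h$-admissible $u$, there is $\Lambda\in\Psi^{-k}$ with the following properties for $\varphi\in C_c^\infty(\pi^{-1}\Omega)$.

(a) $\Lambda\varphi\in C_c^\infty(S)$ and $b\Lambda\varphi=0$.

(b) $C_k^{-1}\|\varphi\|_{-k-i}\le\|\Lambda\varphi\|_{-i}\le C_k\|\varphi\|_{-k-i}$ for $i=0,1$.

(c) $\|[\Lambda,a]\varphi\|+\|[\Lambda,D^*]\varphi\|_*\le C_kh\|\varphi\|_{-k-1}$ for tame $a$ and $D\in\{\Delta,A,B\}$.

(d) $\|[\Lambda,X]\varphi\|\le\vartheta\|\Lambda\varphi\|+C_kh\|X\varphi\|_{-k-1}$.

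The constant $C_k$ and the threshold for $h$ may depend on $k$ and $\vartheta$, but not on $u$ or $\tau$. The required smallness of $\varepsilon$ and $1/\tau$ is independent of $k$ and $\vartheta$.

*Proof.* Let $\tilde u=S_\mu u$, where $\mu$ will be fixed independently of $h$. Tildes denote the objects built from $\tilde u$. Let $N$ be given by Lemma 5 for $\tilde u$. Put $\lambda=m(N)\in S^{-k}$, where $m>0$ is smooth, $m=1$ on $[0,1]$, and $m(s)=s^{-k}$ for $s\ge2$.

All symbol seminorms of $\lambda$ are bounded in terms of $k$ and $\mu$. Those involving at most two derivatives are bounded independently of $\mu$.

Quantize $\lambda$ with kernel supported in a fixed small neighbourhood of the diagonal. This gives (a). Ellipticity and (8) give (b), with a constant independent of $\mu$ once $h$ is small depending on $\mu$.

*Proof of (c).* The bound for $[\Lambda,a]$ follows from (9). Fix finitely many vertical vector fields $V_i$, with bounded derivatives, that uniformly span the vertical distribution. Let $V$ be one of them. Its cotangent lift $\mathbf V$ preserves $\{\eta=0\}=\pi^*T^*M$ and leaves the underlying covector on $M$ fixed. On this set $\lambda=m(|\xi|_g)$, so $\mathbf V\lambda$ vanishes there. Taylor's formula gives $\mathbf V\lambda=\sum\zeta(V_i)p_i$ with $p_i\in S^{-k-1}$. Hence
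$$[\Lambda,V]=h\Big(T_0+\sum V_iT_i\Big),\qquad T_0,T_i\in\Psi^{-k-1}.$$
Since $[\Psi^{-k-1},V_i]\subset\Psi^{-k-1}$, the commutator $[\Lambda,V_iV_j]$ is a sum of terms $hV^\gamma T$. Here $V^\gamma$ is a product of at most two of the fields and $T\in\Psi^{-k-1}$.

Now write $D^*=\sum V^\gamma a_\gamma$ with tame $a_\gamma$. Then (c) follows from
$$[\Lambda,V^\gamma a]=[\Lambda,V^\gamma]a+V^\gamma[\Lambda,a],\qquad\|V^\gamma\chi\|_*\le C\|\chi\|.$$

*Proof of (d).* In this paragraph $C_k$ is independent of $\mu$. The vector field $Y=X-\tilde X$ satisfies $|Y|_1\le C/\mu$. Write $Y=\sum a_j\partial_j$ in charts, and apply (8) and (9) to $[\Lambda,a_j]\partial_j+a_j[\Lambda,\partial_j]$. This gives
$$\|[\Lambda,Y]\varphi\|+h\|Y\varphi\|_{-k-1}\le(C_k\mu^{-1}+C_{k,\mu}h^{1/2})\|\varphi\|_{-k}.$$
By Lemma 5, over $M\setminus\operatorname{supp}b$ we have $\tilde{\mathbf X}\lambda=p\,\tilde\sigma$, with $p\in S^{-k-1}$ and $|p|\le C_k\langle\zeta\rangle^{-k-1}$. Since $\tilde\sigma$ is the symbol of $h\tilde X/i$,
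$$\|[\Lambda,\tilde X]\varphi\|\le C_kh\|\tilde X\varphi\|_{-k-1}+C_{k,\mu}h\|\varphi\|_{-k}$$
for small $h$. Combine these two estimates with (b). Choosing first $\mu$ large and then $h$ small gives (d). ∎

## 6. Solving the linearized equation

Let $\|f\|_{k,\mathrm{ul}}$ be the supremum of the $H_h^k$ norms of $f$ over the preimages of unit balls of $M$.

**Proposition 7.** There are $\varepsilon,\tau_0>0$, and constants $h_k,C_k>0$ for each $k\ge5$, with the following property. Let $\tau\ge\tau_0$, $h\le h_k$, and let $u$ be $h$-admissible. For every even $f$ with $\|f\|_{k,\mathrm{ul}}<\infty$ there is an odd $w$ such that
$$Pw=f\ \text{ over }\Omega,\qquad\|w\|_{k,\mathrm{ul}}\le C_k\|f\|_{k,\mathrm{ul}}.$$

*Proof.* We first prove a dual estimate. Let $q$ be tame with $|q|_0\le\vartheta$. For $\varphi\in C_c^\infty(\pi^{-1}\Omega)$ put
$$\varphi_j=(X+q)^j\varphi,\qquad G=\Delta^*\varphi_3+A^*\varphi_1-B^*\varphi_0.$$
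We claim that if $\vartheta$, $\varepsilon$ and $1/\tau$ are small, independently of $k$, then
$$\|\varphi\|_{-k}\le C_k\|G\|_{-k}\qquad(h\le h_k).\tag{10}$$

Let $\psi_j=\Lambda\varphi_j$ and $\mathcal M=\|\psi_0\|+\|\psi_1\|+\|\psi_2\|$. Put
$$\mathcal E=h\mathcal M+h\|\varphi_3\|_{-k-1}.$$
Below, constants $C$ without a subscript are independent of $k$ and $\vartheta$. Lemma 6 gives
$$\|X\psi_j-\psi_{j+1}\|\le2\vartheta\mathcal M+C_k\mathcal E\qquad(j=0,1,2),$$
$$\|\Delta^*\psi_3\|_*\le C\|\Lambda G\|+o(1)\mathcal M+C_k\mathcal E.$$
The term $o(1)$ comes from the coefficients of $A$ and $B$, so it is independent of $k$.

Apply the second estimate of Proposition 4 to $\psi_2$, and the first to $\psi_1$ and $\psi_0$. We obtain
$$\mathcal M+\|\psi_3\|_{H^{-1/2}}\le C\|\Lambda G\|+(C\vartheta+o(1))\mathcal M+C_k\mathcal E.$$
Now fix $\vartheta$, $\varepsilon$ and $\tau_0$ so that $C\vartheta+o(1)\le\frac12$.

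By Lemma 6(b) and the inequality $\langle h\zeta\rangle^{-1}\le h^{-1/2}\langle\zeta\rangle^{-1/2}$,
$$h\|\varphi_3\|_{-k-1}\le C_kh\|\psi_3\|_{-1}\le C_kh^{1/2}\|\psi_3\|_{H^{-1/2}}.$$
So $C_k\mathcal E$ can be absorbed for small $h$. This proves (10).

Next write $f=\sum f_\alpha$, using a uniform partition of unity on balls $B(x_\alpha,2)$ with 1-separated centres. Let $d_\alpha$ be a smoothing of $\operatorname{dist}(x_\alpha,\cdot)$, at bounded distance from it, with uniformly bounded derivatives of all positive orders. For a small fixed $\kappa>0$, the function
$$q=\operatorname{div}X+\kappa Xd_\alpha$$
is tame. It satisfies $|q|_0\le\vartheta$, after decreasing $\varepsilon$ and $1/\tau_0$, because $\operatorname{div}X=o(1)$. With this $q$,
$$(e^{\kappa d_\alpha}Pe^{-\kappa d_\alpha})^*\varphi=-G.$$
By (10) and the Hahn–Banach theorem there is $w_\alpha$ with
$$Pw_\alpha=f_\alpha\ \text{ over }\Omega,\qquad\|e^{\kappa d_\alpha}w_\alpha\|_k\le C_k\|f\|_{k,\mathrm{ul}}.$$

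The curvature of the rescaled metric is $O(\tau^{-2})$. By Bishop's inequality, for large $\tau_0$ a ball of radius $s$ contains at most $Ce^{\kappa s/2}$ of the points $x_\alpha$. So $w=\sum w_\alpha$ converges locally and satisfies the required bound.

Finally, since $H$ is even, $P$ anticommutes with $\theta\mapsto-\theta$. So we may replace $w$ by its odd part. ∎

## 7. Proof of Theorem A

Fix $\varepsilon$ as in Proposition 7. Let $e(u)$ be the supremum of $|\mathrm{Ric}(u)-K|$ over $\Omega$.

**Lemma 8.** For each integer $a\ge a_0:=10r$ there is $L_a$, independent of $\tau\ge\tau_0$, with the following property. Suppose $\rho\ge L_a$, $u$ is $\rho^{-1}$-admissible, and $e(u)\le\rho^{-a}$. Put $\rho_+=\rho^{3/2}$. Then there is an even $v$ with
$$|v|_{\lfloor a/2\rfloor}\le\rho^{-1},\qquad e(u+S_{\rho_+}v)\le\rho_+^{-(a+1)}.$$

*Proof.* Constants here may depend on $a$. Put $k=4a$ and $h=\rho^{-5/4}$. Then $u$ is $h$-admissible, and $h\le h_k$ if $L_a$ is large.

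By Lemma 2, $\partial Z$ has uniform collars. So Seeley's extension operator [Se] from $\pi^{-1}\overline\Omega$ to $S$ is uniformly bounded in each $C^m$. Let $f$ be the even part of the extension of $\mathrm{Ric}(u)-K$. Then
$$|f|_0\le C\rho^{-a},\qquad h^k|f|_k\le Ch^k(1+|u|_{k+4})\le Ch^k\rho^k=C\rho^{-a}.$$
By interpolation, $h^m|f|_m\le C\rho^{-a}$ for all $m\le k$.

Solve $Pw=-2f$ over $\Omega$ by Proposition 7, and put $v=Xw$, which is even. Since $\dim S=2n-1$, Sobolev embedding gives
$$|w|_{m+1}+|v|_m\le Ch^{-m-n-1}\rho^{-a}\qquad(m\le k-n-1).\tag{11}$$
In particular $|v|_{\lfloor a/2\rfloor}\le C\rho^{-3a/8+5(n+1)/4}$, which is at most $\rho^{-1}$ for large $\rho$.

By Lemma 3, $f+D\mathrm{Ric}(u)[v]=-Y_wf$ over $\Omega$. Taylor's formula therefore gives
$$e(u+S_{\rho_+}v)\le C\big(|w|_1|f|_1+|v|_4^2+|v-S_{\rho_+}v|_4\big).$$
By (11), the first two terms are at most $Ch^{-2(n+5)}\rho^{-2a}$. Taking $m=k-n-1$ in (11), the third is at most
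$$C\rho_+^{-(k-n-5)}h^{-k}\rho^{-a}=C\rho^{-2a+3(n+5)/2}.$$
The total is at most $C\rho^{-2a+3(n+5)}$. Since $a>6n+33$, this is at most $\rho^{-3(a+1)/2}$ for large $\rho$. ∎

Choose $\rho_0\ge L_{a_0}$, and put $\rho_{j+1}=\rho_j^{3/2}$. Take $\rho_0$ so large that $\sum\rho_j^{-1}\le\min(1,\varepsilon/D_0)$. All choices so far are independent of $\tau$. By scaling, $e(0)=O(\tau^{-2})$. So we can now fix $\tau$ with $e(0)\le\rho_0^{-a_0}$.

Start with $u_0=0$. Given $(u_j,\rho_j,a_j)$, take $v_j$ from Lemma 8 and set
$$u_{j+1}=u_j+S_{\rho_{j+1}}v_j.$$
Put $a_{j+1}=a_j+1$ if $\rho_{j+1}\ge L_{a_j+1}$, and $a_{j+1}=a_j$ otherwise. We have
$$|u_{j+1}|_{r+m}\le D_m\rho_{j+1}^m\sum_{i\le j}\rho_i^{-1}.$$
So $u_{j+1}$ is $\rho_{j+1}^{-1}$-admissible, and the induction continues.

Since $\rho_j\to\infty$, also $a_j\to\infty$. Hence for each $m$ we have $|v_j|_m\le\rho_j^{-1}$ for all large $j$. Thus $u_j$ converges in every $C^m$ to a smooth even $u$ with $|u|_r\le\varepsilon$ and $e(u)=0$.

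The norm dual to $e^uH_0$ is a reversible Finsler metric. After undoing the rescaling, it satisfies $\mathrm{Ric}=KF^2$ over $\Omega$. The comparison with $g$ holds if $H_0$ was chosen close enough to $1$ and $\varepsilon$ small enough. The volume statement is part of Lemma 2. ∎

## 8. Proof of the corollaries

For the statement about germs, extend $K$ to a compactly supported function on Euclidean $\mathbb R^n$. Apply Theorem A with $x_0$ the base point of the germ.

Let $M$ be connected and noncompact. By Greene's theorem [G], it has a metric of bounded geometry. Apply Theorem A, either with $K=c$ or with a compactly supported $K$ such that $dK(x_0)\ne0$. It suffices to embed $M$ in $M\setminus Z$ by a map equal to the identity near $x_0$, and to pull back $F$.

The embedding comes from the standard procedure of pushing points to infinity. Shrinking the balls identifies $M\setminus Z$ with the complement of a closed discrete set $D$. Exhaust $M$ by compact sets whose complements have no relatively compact components. Join each point of $D$ to infinity by a proper ray that avoids every member of the exhaustion not containing that point. The resulting family of rays is locally finite. Since $n\ge3$, general position makes the rays embedded, disjoint, and disjoint from $x_0$. Their complement is diffeomorphic to $M$, by a map equal to the identity outside disjoint tubular neighbourhoods of the rays. This gives the embedding.

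If $M$ is closed, apply Theorem A with $K=c$. The finitely many balls of $Z$ can be moved into any given nonempty open set by a diffeomorphism of $M$. ∎

## References

[AD] J. C. Álvarez Paiva, C. Durán, *Geometric invariants of fanning curves*, Adv. Appl. Math. 42 (2009).

[ASKS] M. Aqib, H. M. Shah, P. Kumar, A. Shriwastawa, *Finite volume Einstein Finsler warped product manifolds of non-positive or non-negative scalar curvature*, arXiv:2602.00601.

[AZ] A. Agrachev, I. Zelenko, *Geometry of Jacobi curves I*, J. Dynam. Control Systems 8 (2002).

[BLR] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).

[BR] D. Bao, C. Robles, *Ricci and flag curvatures in Finsler geometry*, MSRI Publ. 50 (2004).

[DKY] S. Deng, D. Cs. Kertész, Z. Yan, *There are no proper Berwald–Einstein manifolds*, Publ. Math. Debrecen 86 (2015).

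[DZ] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.

[G] R. Greene, *Complete metrics of bounded curvature on noncompact manifolds*, Arch. Math. 31 (1978).

[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).

[HVF] S. Heefer, F. F. Villaseñor, A. Fuster, *Einstein-Kropina metrics and their application in Finsler gravity*, arXiv:2606.07121.

[IJM] M. Inagaki, M. Á. Javaloyes, P. Marçal, *Null flag curvature of anisotropically conformal pseudo-Finsler metrics*, arXiv:2611.21002.

[JS] M. Á. Javaloyes, B. L. Soares, *Anisotropic conformal invariance of lightlike geodesics in pseudo-Finsler manifolds*, Class. Quantum Grav. 38, no. 2.

[Se] R. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. AMS 15 (1964).

[St] M. Streil, *Pinching on open manifolds*, arXiv:1009.2912.

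[V] F. F. Villaseñor, *Schur theorem for the Ricci curvature of any weakly Landsberg Finsler metric*, arXiv:2304.08933.

[Ze] E. Zehnder, *Generalized implicit function theorems with applications to some small divisor problems I*, Comm. Pure Appl. Math. 28 (1975).

[Zw] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
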